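\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{url,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\title{A subspace theorem for values of $G$-functions\\ at arbitrary rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a form of the parametric subspace theorem for the values of a system of $G$-functions at any non-singular rational point.
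The classical requirement that the point be very close to the origin is replaced by a condition on the monodromy.
For hypergeometric equations of order $r$ whose parameters have denominator $N$, we deduce that for arbitrary weights and every large $Q$, all but $O(\varepsilon^{-2}\log^2N)$ of the $r$ successive minima lie between $Q^{-\varepsilon}$ and $Q^{\varepsilon}$.
We also obtain an asymptotically optimal Diophantine exponent for Hankel matrices of odd zeta values.
The proof combines Siegel's method with a Riemann--Hilbert problem whose jumps have small rank.
\end{abstract}

\section{Introduction}

Until recently, the main question about $\zeta(3),\zeta(5),\zeta(7),\dots$ was how many of them are irrational.
Ap\'ery \cite{Ape} dealt with $\zeta(3)$.
Ball and Rivoal \cite{BR} showed that the values up to $\zeta(s)$ span a space of dimension $\gg\log s$ over $\bbQ$, and Fischler \cite{Fis} raised this to $\gg\sqrt{s/\log s}$.
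After Fauzan's proof \cite{Fau} that $\zeta(5)\notin\bbQ$, Fischler, Lai, Sprang and Zudilin \cite{FLSZ} used Hankel determinants to find
\[
\gg\sqrt{\frac{s\log\log s}{\log s}}
\]
irrational numbers among these values.
They also asked for an understanding of the structures behind such proofs.

In December 2026, OpenAI released a formal development which, as reported in \cite{Xia} (see also \cite{Asa}), proves that $\pi$ and the odd zeta values are algebraically independent and determines the transcendence degree of very general fields of periods.
We make no use of that work.
The reported statements are qualitative, and leave open how well periods can be approximated by rational numbers.
This is the question we take up.

The model is Schmidt's subspace theorem in parametric form.
Let $\xi_1,\dots,\xi_r$ be a basis of $\bbR^r$, and let $c_1,\dots,c_r$ be real \emph{weights} with
\begin{equation}\label{weights}
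c_1+\dots+c_r=0,\qquad \max_i c_i-\min_i c_i\le1.
\end{equation}
For $Q>1$, denote by $\lambda_1\le\dots\le\lambda_r$ the successive minima, with respect to $\bbZ^r$, of the parallelepiped
\[
\{y\in\bbR^r:\ |\xi_i\cdot y|\le Q^{c_i}\ \text{for}\ 1\le i\le r\}.
\]
By Minkowski's theorem, $\lambda_1\cdots\lambda_r\asymp1$.
If the $\xi_i$ are algebraic, then every $\lambda_i$ is $Q^{o(1)}$ unless a rational subspace prevents it \cite{Sch,FW}.
Algebraic independence gives no such control.
For a Liouville-type basis with algebraically independent coordinates, half of the minima can be as small as $Q^{-1/2+o(1)}$ along a sequence of values of $Q$.

Periods are expected to behave like algebraic numbers in this respect.
Optimal exponents have just been obtained for $\pi$ \cite{OAI} and for logarithms of rational numbers \cite{Chu}.
For general $G$-functions, the Diophantine inequalities of Bombieri \cite{Bom} and of the Chudnovskys \cite{CC} require a point that is very close to the origin in terms of its height.
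At other points there are lower bounds for dimensions \cite{FR,Fis}, and results on particular constants such as those of \cite{CDT}.

In this paper the point is arbitrary, and the hypothesis is placed on the monodromy.
Consider a system
\begin{equation}\label{system}
Y'=A(z)Y,\qquad A\in\Mat_r(\bbQ(z)),\quad r\ge2,
\end{equation}
where the poles of $A$ lie in a non-empty finite set $\Sigma\subset\bbC$ and the singularities in $\Sigma\cup\{\infty\}$ are regular.
Fix $x\in\bbQ\setminus\Sigma$, and let $\Phi(z)$ be the fundamental matrix with $\Phi(x)=I$.
We say that the system has \emph{size at most $\sigma$} if there are positive integers $D_j=O(e^{\sigma j})$ such that $D_j$ is a common denominator of the Taylor coefficients of $\Phi$ and $\Phi^{-1}$ at $x$ of order at most $j$.
Such a $\sigma$ exists exactly when the entries of these two matrices are $G$-functions of $z-x$.

We identify a solution with its value at $x$, so that the monodromy matrices $M_\gamma$ act on $\bbC^r$.
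Fix a finite generating set $\mathcal G$ of $\pi_1(\bbC\setminus\Sigma,x)$.
Call a subspace $B\subset\bbC^r$ \emph{$a$-admissible} if it has the following two properties:
\begin{itemize}
\item[(A)] $\dim(B+M_\gamma B)\le\dim B+a$ for every $\gamma\in\mathcal G$;
\item[(T)] every monodromy-invariant subspace $W$ satisfies $W\cap B=0$ or $W+B=\bbC^r$.
\end{itemize}
Property (A) says that $B$ is almost invariant.
Property (T) is automatic when the monodromy is irreducible.

\begin{theorem}\label{main}
Let the system \eqref{system} have size at most $\sigma\ge1$, and let $a\ge1$.
Let $c_1\le\dots\le c_r$ satisfy \eqref{weights}, and suppose that $B_i=\Span_\bbC(\xi_1,\dots,\xi_i)$ is $a$-admissible whenever $c_i<c_{i+1}$.
Then, for all $Q\ge Q_0$,
\begin{equation}\label{minima}
Q^{-\Delta/\sqrt i}\le\lambda_i\le Q^{\Delta/\sqrt{r+1-i}}\qquad(1\le i\le r),
\end{equation}
where $\Delta=C\sqrt{a\sigma\log r}$.
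The constant $C$ depends only on $\Sigma$, $x$ and $\mathcal G$, and $Q_0$ does not depend on the weights.
\end{theorem}

Thus at most $2\Delta^2/\varepsilon^2$ of the minima lie outside $[Q^{-\varepsilon},Q^{\varepsilon}]$.
The rank enters $\Delta$ only through $\sigma$ and $\log r$.
For hypergeometric equations one can take $a=1$ for every ordering of the Frobenius basis, and so the weights are unrestricted.

\begin{theorem}\label{hyp}
Let $r\ge2$, let $N$ be a positive integer, and let $\alpha_1,\dots,\alpha_r,\beta_1,\dots,\beta_r\in N^{-1}\bbZ$.
Assume that the $\beta_i$ are distinct modulo $\bbZ$ and that no difference $\alpha_k-\beta_i$ is an integer.
For a rational number $x$ with $0<|x|<1$, put
\[
\xi_i=\bigg(\sum_{n=0}^\infty(n+\beta_i)^j\prod_{k=1}^r\frac{(\beta_i-\alpha_k)_n}{(\beta_i-\beta_k+1)_n}\;x^n\bigg)_{0\le j<r}\qquad(1\le i\le r).
\]
Then \eqref{minima} holds for all weights satisfying \eqref{weights}, in any order, and all $Q\ge Q_0$, with $\Delta=C\sqrt{\log N\log r}$.
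Here $C$ depends only on $x$, and $Q_0$ does not depend on the weights.
\end{theorem}

The choice $\alpha_k=0$, $\beta_i=i/(r+1)$ gives the Picard--Fuchs equation of the Dwork family of Calabi--Yau hypersurfaces of dimension $r-1$.
In that case $\Delta=O(\log r)$.

The theorem also applies to odd zeta values.
Write $h_k=(2k)!\,(1-4^{-k})\zeta(2k+1)$, and let $\|\cdot\|_{\bbZ}$ denote the distance to the nearest integer.

\begin{theorem}\label{zeta}
There are absolute constants $C$ and $s_0$ with the following property.
If $s\ge s_0$, $(q_1,\dots,q_s)\in\bbZ^s$ and $H=\max_j|q_j|$ is large enough in terms of $s$, then
\[
\max_{1\le i\le s}\bigg\|\sum_{j=1}^sh_{i+j-1}\,q_j\bigg\|_{\bbZ}>H^{-1-\delta},\qquad\text{where}\quad\delta=Cs^{-1/3}(\log s)^{2/3}.
\]
\end{theorem}

By Dirichlet's theorem, the inequality fails for infinitely many vectors if $\delta$ is replaced by~$0$.

Property (T) cannot be dropped from Theorem \ref{main}, since for $A=0$ every basis satisfies~(A).
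The factor $\sqrt a$ is also of the right order, up to logarithms.
Indeed, for the Dwork equation every subspace is $r$-admissible.
If $r$ is even, the $\xi_i$ are rational and the weights are $\pm1/2$, then $\lambda_{r/2}\ll Q^{-1/2}$, which forces $\Delta\ge\sqrt{r/8}$.

We should also say what is not achieved.
The lower bound in \eqref{minima} is trivial for $i\le\Delta^2$.
So Theorem \ref{main} falls short of a full subspace theorem, and we obtain no irrationality measure for an individual $\zeta(2k+1)$.
We have not computed $Q_0$.

\medskip
The plan of the proof is as follows.
In \S\ref{sec2} we pair the solutions of \eqref{system} with one vector $P$ of polynomials, and take Taylor coefficients at $x$.
This produces rational vectors $v_0,v_1,\dots$, about which we need three facts:
\begin{itemize}
\item Their denominators are controlled by $\sigma$.
In \S\ref{sec3} we give a criterion for $\sigma$ to be logarithmic in $r$.
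\item For a suitable $P$, the first of them lie in a slight dilate of the parallelepiped.
This is shown in \S\ref{sec4}, using (A).
\item Enough of them are linearly independent.
This is shown in \S\ref{sec5}, where (T) takes care of the degenerate cases.
\end{itemize}
Theorem \ref{main} is proved in \S\ref{sec6}, and Theorems \ref{hyp} and \ref{zeta} in \S\ref{sec7}.

This outline is that of Siegel and Shidlovsky, and the closest earlier work we know is \cite{Fis}.
There, too, a non-explicit auxiliary function is differentiated at a point that is not small, at a cost in denominators that is only logarithmic in the number of functions.
The idea of making an auxiliary function small, instead of making it vanish, is Waldschmidt's \cite{Wal}.
The new step is Proposition \ref{thin}.
It shows that, to make all the functions attached to $B$ as small as $e^{-k}$, the number of linear conditions grows with $k$ at the rate $O(a\log r)$, however large $\dim B$ may be.

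\medskip
\noindent\textbf{Declaration of generative AI use.}
This paper was produced by an AI model.
It has not been refereed or formally verified.

\section{Construction}\label{sec2}

In \S\S\ref{sec2} and \ref{sec4}--\ref{sec6} we keep the hypotheses of Theorem \ref{main}.
The letter $C$ denotes constants that depend only on $\Sigma$, $x$ and $\mathcal G$.
The letter $K$ denotes constants that may also depend on the system, on $a$ and $\sigma$, and on the basis $(\xi_i)$ or the subspace $B$ under discussion.
Neither depends on $Q$, on the weights, or on the data $n$ and $P$ below, and both may change from line to line.
For large $n$, any factor $K$ or power of $n$ can be absorbed into $C^n$.
The dot product is bilinear, and $|\cdot|$ is the Euclidean or Hermitian norm, also on exterior powers.

Let $n$ be a large integer.
We identify $\bbC^{rn}$ with the space of vectors of polynomials
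\[
P(z)=\sum_{l=0}^{n-1}p_l\,(z-x)^l,\qquad p_l\in\bbC^r.
\]
For $\eta\in\bbC^r$, put
\begin{equation}\label{deff}
f_\eta(z)=P(z)\cdot\Phi(z)\eta=\sum_{j=0}^\infty(v_j\cdot\eta)\,(z-x)^j.
\end{equation}
The vectors $v_j\in\bbC^r$ depend linearly on $P$.
If $p_l$ is the first non-zero coefficient of $P$, then $v_l=p_l$.
By the definition of the size,
\begin{equation}\label{integral}
D_jv_j\in\bbZ^r\qquad\text{whenever }P\in\bbZ^{rn}.
\end{equation}

Finally, write $t=\log Q$, and let $g$ be the linear map that sends $\xi_i$ to $Q^{c_i}e_i$, where $(e_i)$ is the standard basis.

\section{Arithmetic estimates}\label{sec3}

This section is needed only for the applications.
Its logarithmic bound is of the same nature as those in \cite{DR} and \cite{Fis}.
Define matrices $A_j(z)$ by $Y^{(j)}/j!=A_jY$ for all solutions $Y$, and put $A_j^*=z^j(1-z)^jA_j$.

\begin{lemma}\label{size}
Suppose that \eqref{system} has the form $Nz(1-z)Y'=M(z)Y$, where $N$ is a positive integer and $M\in\Mat_r(\bbZ[z])$ has degree at most $1$.
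Then $N^jj!\,A_j^*$ is a matrix over $\bbZ[z]$ of degree at most $j$.

Suppose moreover that there is $K\ge1$ such that, for all $j\ge1$ and all primes $p\nmid N$, the coefficients of $A_j^*$ have $p$-adic valuation at least $-2r^2\log_p(Kj)$.
Then, at any $x\in\bbQ\setminus\{0,1\}$, the system has size at most $C\log(Nr)$, where $C$ depends only on $x$.
\end{lemma}

\begin{proof}
Put $\vartheta=Nz\,\dd/\dd z$ and $M_j=N^jj!\,A_j^*$, so that $\prod_{k<j}(\vartheta-Nk)Y=(1-z)^{-j}M_jY$.
Then $M_0=I$ and
\[
M_{j+1}=(1-z)(\vartheta M_j-NjM_j)+NjzM_j+M_jM,
\]
which proves the first assertion.

Let $E_J$ be the least common denominator of $A_0^*,\dots,A_J^*$.
It divides $N^JJ!$.
For large $J$, we bound the contributions to $\log E_J$ as follows.
The primes dividing $N$ contribute at most $2J\log N$.
The other primes $p\le J/r^2$ contribute at most $2r^2\log(KJ)\,\pi(J/r^2)\le CJ$, by Chebyshev's estimate.
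The remaining ones contribute at most
\[
J\sum_{J/r^2<p\le J}\frac{\log p}{p-1}\le J(2\log r+C),
\]
by Mertens' estimate.
Hence $\log E_J\le CJ\log(Nr)$.

Taylor's formula gives
\[
\Phi(z)=\sum_jA_j(x)(z-x)^j,\qquad\Phi(z)^{-1}=\sum_jA_j(z)(x-z)^j.
\]
If $x=x_1/x_2$ with $x_1,x_2\in\bbZ$, we can therefore take $D_J=E_J\,|x_1x_2(x_2-x_1)|^J$.
\end{proof}

\section{Analytic behaviour}\label{sec4}

Write $\Sigma=\{z_1,\dots,z_m\}$.
Choose $\omega$ with $|\omega|=1$ such that the rays $R_\nu=z_\nu+\omega\bbR_{\ge0}$ are pairwise disjoint and avoid $x$.
Their complement $\Omega$ is simply connected.
Choose $\rho\in(0,1)$ such that $\Omega$ contains the closed disc $|z-x|\le\rho$.
For large $n$ we have the trivial bound
\begin{equation}\label{trivial}
\max_{|z-x|=\rho}|f_\eta(z)|\le C^n|P|\,|\eta|.
\end{equation}

We use the following form of the Riemann--Hilbert correspondence.
Every finite-dimensional representation of $\pi_1(\bbC\setminus\Sigma)$ is the monodromy of a multivalued invertible holomorphic matrix on $\bbC\setminus\Sigma$ which, together with its inverse, grows at most polynomially in sectors at the points of $\Sigma\cup\{\infty\}$.
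This follows from \cite[II.5]{Del}, because algebraic vector bundles on $\bbC\setminus\Sigma$ are trivial.

\begin{proposition}\label{thin}
Let $B\subset\bbC^r$ be a subspace of dimension $b$ with property \textup{(A)}.
Let $n$ be sufficiently large, and let $k$ be an integer with $1\le k\le r^3n$.
Then there is a subspace $\mathcal N\subset\bbC^{rn}$ of codimension at most $bn+C(n+ak\log r)$ such that
\[
\max_{|z-x|=\rho}|f_\eta(z)|\le C^ne^{-k}|P|\,|\eta|\qquad\text{for all }P\in\mathcal N,\ \eta\in B.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: jumps of small rank.}
On $\Omega$ the matrix $\Phi$ is single-valued.
Its boundary values on the two sides of $R_\nu$ satisfy $\Phi_+=\Phi_-T_\nu$.
Here $T_1,\dots,T_m$ are the monodromy matrices of loops that freely generate $\pi_1(\bbC\setminus\Sigma,x)$ and are words of length at most $C$ in $\mathcal G$.

The function $d(M)=\dim(B+MB)-b$ satisfies $d(M^{-1})=d(M)$ and $d(MM')\le d(M)+d(M')$.
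Hence $d(T_\nu)\le Ca$.
Choose an automorphism $T_\nu'$ of $B$ that agrees with $T_\nu$ on $B\cap T_\nu^{-1}B$.
Then the map
\[
E_\nu=T_\nu|_B-T_\nu'\colon B\to\bbC^r
\]
has rank at most $Ca$.
Fix a basis $\mathcal E_\nu$ of its image.

The Riemann--Hilbert correspondence provides a holomorphic family of isomorphisms $\Psi(z)\colon B\to\bbC^b$, $z\in\Omega$, such that $\Psi_+=\Psi_-T_\nu'$ on $R_\nu$ and $\Psi^{\pm1}$ have polynomial growth.
It does not depend on $n$.
Viewing $P$ as a row vector, define
\[
F=P\,\Phi|_B\,\Psi^{-1}.
\]
This is a holomorphic map from $\Omega$ to $\bbC^b$, and $f_\eta=F\Psi\eta$ for $\eta\in B$.
Its jump across $R_\nu$ is
\[
F_+-F_-=P\,\Phi_-E_\nu\,(T_\nu')^{-1}\Psi_-^{-1}.
\]
Write points of $R_\nu$ as $z=z_\nu+\omega y$ with $y>0$, and put $y_*=\min(y,1/y)$.
Then
\begin{equation}\label{jump}
|F_+(z)-F_-(z)|\le Ky_*^{-K}\max_{\eta\in\mathcal E_\nu}|P(z)\Phi_-(z)\eta|.
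\end{equation}
The polynomial growth of $\Phi$ gives, for $\eta\in\mathcal E_\nu$,
\begin{equation}\label{crude}
|P(z)\Phi_-(z)\eta|\le C^n|P|\,(1+y)^ny_*^{-K}.
\end{equation}

\emph{Step 2: making the jumps small.}
Put $L=2r^4$.
For each $\nu$ and each $\eta\in\mathcal E_\nu$, consider the function of a real variable $\tau$ given by
\[
G(\tau)=\frac{P(z_\nu+\omega y)\,\Phi_-(z_\nu+\omega y)\,\eta}{(1+y)^n},\qquad y=e^{w},\quad w=\sinh\tau.
\]
We continue it to complex $\tau$.
Call $w\in\bbC$ bad if $z_\nu+\omega e^w\in\Sigma$ or $|1+e^w|<(1+|e^w|)/2$.
Every bad $w$ satisfies $|\operatorname{Re}w|\le C$ and $|\operatorname{Im}w|\ge1/C$.
On the other hand, if $|\operatorname{Im}\tau|\le\epsilon<1$, then $w=\sinh\tau$ satisfies $|\operatorname{Im}w|\le\epsilon(1+2|\operatorname{Re}w|)$.
So for some $\epsilon\in(0,1)$ depending only on $\Sigma$ and $\omega$, no $\tau$ in the strip $|\operatorname{Im}\tau|\le\epsilon$ gives a bad $w$, and $G$ is holomorphic on this strip.

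The part of the strip where $|\operatorname{Re}\tau|\le1+\operatorname{arsinh}L$ is compact and independent of $n$.
The continuation of $\Phi_-$ is bounded there, and so $|G|\le C^n|P|$ there.

Cover the interval $|\tau|\le\operatorname{arsinh}L$ by at most $C\log r$ discs of radius $\epsilon/e$ centred on it.
Require $G$ to vanish to order $k$ at each centre.
Over all $\nu$ and $\eta$, this imposes at most $Cak\log r$ linear conditions on $P$.
The Schwarz lemma in the concentric discs of radius $\epsilon$ then gives
\begin{equation}\label{small}
|P(z)\Phi_-(z)\eta|\le C^ne^{-k}|P|\,(1+y)^n\qquad\text{for }\eta\in\mathcal E_\nu,\ |\log y|\le L.
\end{equation}

\emph{Step 3: Cauchy's formula.}
Put $l=\lceil n/r\rceil$ and $n'=n+(m+1)l$.
Require also that $F$ vanish to order $n'$ at $x$.
This imposes $bn'\le bn+Cn$ further conditions.
Let $\mathcal N$ be the subspace defined by all our conditions, and let $P\in\mathcal N$.
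Put
\[
\varphi(z)=(z-x)^{-n'}\prod_{\nu=1}^m(z-z_\nu)^l.
\]
The function $\varphi F$ is holomorphic on $\Omega$.
For large $n$ it tends to $0$ at each $z_\nu$ and is $O(|z|^{-2})$ at infinity.
Hence, with suitable orientations,
\[
\varphi(z)F(z)=\frac1{2\pi\ii}\sum_{\nu=1}^m\int_{R_\nu}\frac{\varphi(u)\big(F_+(u)-F_-(u)\big)}{u-z}\,\dd u\qquad(z\in\Omega).
\]
On $R_\nu$ we have $|\varphi|\le C^ny_*^{\,l}(1+y)^{-n}$.
On the circle $|z-x|=\rho$ we have $|\varphi|\ge C^{-n}$.
Combining these bounds with \eqref{jump}--\eqref{small}, we find that on this circle
\[
|F(z)|\le C^n|P|\bigg(e^{-k}\int_0^\infty y_*^{\,l-K}\,\dd y+\int_{|\log y|>L}y_*^{\,l-K}\,\dd y\bigg).
\]
For large $n$ the first integral is at most $2$, and the second is at most $e^{-Ll/2}\le e^{-r^3n}\le e^{-k}$.
Since $f_\eta=F\Psi\eta$, the proposition follows.
\end{proof}

We can now choose the auxiliary vector $P$.

\begin{proposition}\label{aux}
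Let $n$ be sufficiently large, and let $1\le t\le r^3n$.
There is a non-zero $P\in\bbZ^{rn}$ such that
\begin{equation}\label{vbound}
|v_j\cdot\xi_i|\le C^{n+j}Q^{c_i+\varepsilon}\qquad(j\ge0,\ 1\le i\le r),
\end{equation}
where $\varepsilon=C(n+at\log r)/(rn)$.
\end{proposition}

\begin{proof}
Consider the injective real linear map
\[
\mathcal L\colon\bbR^{rn}\to\ell^2,\qquad P\mapsto\big((\rho/2)^jQ^{-c_i}\,v_j\cdot\xi_i\big)_{j\ge0,\ 1\le i\le r}.
\]
Let $s_1\ge\dots\ge s_{rn}$ be its singular values, which are also those of its complexification.
By \eqref{trivial} and Cauchy's inequalities, the components with a given index $i$ have total norm at most $C^nQ^{-c_i}|P|$.
In particular $s_1\le C^nQ^{-c_1}$.

Suppose that $c_i<c_{i+1}$, and apply Proposition \ref{thin} to $B_i$ with $k=\lceil t\rceil$.
It gives a subspace of codimension at most $in+E$, where $E=\lceil C(n+at\log r)\rceil$.
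On this subspace the components with index $i'\le i$ gain a factor $Q^{-1}$, and $-c_{i'}-1\le-c_{i+1}$ by \eqref{weights}.
So $\mathcal L$ has norm at most $C^nQ^{-c_{i+1}}$ there.
By the min--max principle,
\[
s_\mu\le C^nQ^{-c_{i+1}}\qquad\text{for }\mu>in+E.
\]
If $c_i=c_{i+1}$, the same inequality follows from the one for a smaller index, or from the bound for $s_1$.

Let $\tilde c_1\le\dots\le\tilde c_{rn}$ list each weight $n$ times, and put $\tilde c_\mu=c_1$ for $\mu\le0$.
We have shown that $s_\mu\le C^nQ^{-\tilde c_{\mu-E}}$ for all $\mu$.
Since the weights sum to zero,
\[
-\sum_{\mu=1}^{rn}\tilde c_{\mu-E}=\sum_{\mu=1}^{rn}(\tilde c_\mu-\tilde c_{\mu-E})\le E(c_r-c_1)\le E.
\]
Minkowski's convex body theorem now yields a non-zero $P\in\bbZ^{rn}$ with
\[
|\mathcal LP|\le\sqrt{rn}\,(s_1\cdots s_{rn})^{1/(rn)}\le C^nQ^{E/(rn)}.
\]
This implies \eqref{vbound}.
\end{proof}

\section{Non-vanishing}\label{sec5}

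Let $P$ be given by Proposition \ref{aux}, and put
\[
W=\{\eta\in\bbC^r: f_\eta=0\}=\{\eta\in\bbC^r: v_j\cdot\eta=0\text{ for all }j\}.
\]
The first description shows that $W$ is invariant under the monodromy, and the second that it is defined over $\bbQ$.
Its codimension $r'$ is at least $1$.
Let $J$ be the set of indices $j$ such that $v_j\notin\Span(v_0,\dots,v_{j-1})$.
The $v_j$ with $j\in J$ form a basis of the annihilator $W^\perp$.

The next lemma is a standard form of Shidlovsky's lemma (compare \cite{BB}).
We include the short proof.

\begin{lemma}\label{shid}
We have $\sum_{j\in J}j\le rn+K$.
\end{lemma}

\begin{proof}
The functions $f_\eta$ form a space of dimension $r'$.
By \eqref{deff}, $J$ is the set of orders of vanishing at $x$ of its non-zero elements.
The Wronskian $\mathcal W$ of a basis of this space therefore satisfies
\[
\ord_x\mathcal W=\sum_{j\in J}j-\frac{r'(r'-1)}2.
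\]
The space is stable under the monodromy, so continuation along a loop multiplies $\mathcal W$ by a constant.

The derivatives of order less than $r$ of each $f_\eta$ are $O(|z-z_\nu|^{-K})$ in sectors at $z_\nu$, and $O(|z|^{n+K})$ in sectors at infinity.
The exponent $K$ depends only on the system.
Hence near $z_\nu$ the function $\mathcal W$ is $(z-z_\nu)^{\kappa_\nu}$ times a holomorphic unit, with $\operatorname{Re}\kappa_\nu\ge-K$.
Near infinity it is $z^{\kappa_\infty}$ times a holomorphic unit, with $\operatorname{Re}\kappa_\infty\le rn+K$.
The residue theorem for the rational function $\mathcal W'/\mathcal W$ gives
\[
\sum_{z\in\bbC\setminus\Sigma}\ord_z\mathcal W=\kappa_\infty-\sum_\nu\kappa_\nu.
\]
All terms on the left are non-negative, and the lemma follows.
\end{proof}

The vectors $v_j$ give no information about $W$ itself.
Property (T) shows that $g$ cannot contract $W$ by much.

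\begin{lemma}\label{degenerate}
For large $n$ and all $\eta\in W$, we have $|g\eta|\ge C^{-n}Q^{-\varepsilon}|\eta|$.
\end{lemma}

\begin{proof}
Let $i_-$ be the number of weights smaller than $c_{r'}$, and let $i_+$ be the number of weights at most $c_{r'}$.
Then $i_-<r'\le i_+$.
Each of $B_{i_-}$ and $B_{i_+}$ is admissible, or zero, or all of $\bbC^r$.
Since $\dim W=r-r'$, property (T) gives
\[
W\cap B_{i_-}=0,\qquad W+B_{i_+}=\bbC^r.
\]
These relations hold for every invariant subspace of dimension $r-r'$, and such subspaces form a compact subset of the Grassmannian.
So there is a constant $K$, independent of $W$, such that
\begin{gather*}
\operatorname{dist}(\eta,B_{i_-})\ge|\eta|/K\quad\text{for }\eta\in W,\\
\max_{i\le i_+}|v\cdot\xi_i|\ge|v|/K\quad\text{for }v\in W^\perp.
\end{gather*}
The first inequality implies that $|g\eta|\ge Q^{c_{r'}}|\eta|/K$ on $W$.
We apply the second to the first non-zero coefficient $p_l=v_l$ of $P$, which is an integer vector with $l<n$.
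Together with \eqref{vbound}, this gives $1\le C^nQ^{c_{r'}+\varepsilon}$.
The two estimates prove the lemma.
\end{proof}

\section{Proof of the main theorem}\label{sec6}

We first bound the covolumes of sublattices from below.

\begin{proposition}\label{covolume}
For all sufficiently large $Q$, any linearly independent $\eta_1,\dots,\eta_u\in\bbZ^r$ satisfy
\[
|g\eta_1\wedge\dots\wedge g\eta_u|\ge\exp\big(-Ct\sqrt{ua\sigma\log r}\,\big).
\]
\end{proposition}

\begin{proof}
The left-hand side is at least $Q^{-u}/K$, which suffices if $\sigma\ge r$.
Assume that $\sigma<r$, and take
\begin{equation}\label{choice}
n=\bigg\lceil\frac tr\sqrt{\frac{ua\log r}{\sigma}}\,\bigg\rceil.
\end{equation}
Then $n\to\infty$ with $Q$, and $t\le r^3n$.
Let $P$, $W$ and $J$ be as in \S\ref{sec5}.

Let $\Lambda$ be the lattice spanned by $\eta_1,\dots,\eta_u$.
After a unimodular change of basis, we may assume that $\eta_1,\dots,\eta_{u_0}$ is a basis of $\Lambda\cap W$.
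Put $u_1=u-u_0$, and write
\[
V=|g\eta_1\wedge\dots\wedge g\eta_u|,\qquad V_0=|g\eta_1\wedge\dots\wedge g\eta_{u_0}|,
\]
with $V_0=1$ if $u_0=0$.
By Lemma \ref{degenerate},
\begin{equation}\label{V0}
V_0\ge(C^{-n}Q^{-\varepsilon})^{u_0}\,|\eta_1\wedge\dots\wedge\eta_{u_0}|\ge(C^{-n}Q^{-\varepsilon})^{u_0}.
\end{equation}

Since $W$ is defined over $\bbQ$, the vectors $\eta_{u_0+1},\dots,\eta_u$ are linearly independent modulo $W$.
So there are distinct $j_1,\dots,j_{u_1}\in J$ such that
\[
\mathcal D=\det\big(v_{j_\mu}\cdot\eta_{u_0+\nu}\big)_{1\le\mu,\nu\le u_1}\ne0.
\]
By \eqref{integral}, we have $D_{j_1}\cdots D_{j_{u_1}}|\mathcal D|\ge1$.

The linear form $\eta\mapsto v_j\cdot\eta$ vanishes on $W$.
By \eqref{vbound}, its absolute value is at most $C^{n+j}Q^\varepsilon|g\eta|$.
Project orthogonally to $g\eta_1,\dots,g\eta_{u_0}$ and apply Hadamard's inequality to these linear forms.
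This gives
\[
|\mathcal D|\le\frac V{V_0}\prod_{\mu=1}^{u_1}C^{n+j_\mu}Q^\varepsilon.
\]
We combine the two bounds for $\mathcal D$ with \eqref{V0} and Lemma \ref{shid}.
For large $n$, we obtain
\begin{align*}
-\log V&\le u(Cn+\varepsilon t)+(\sigma+C)(rn+K)+K\\
&\le C\Big(\sigma rn+t+\frac{uat^2\log r}{rn}\Big).
\end{align*}
With the choice \eqref{choice}, the last expression is at most $Ct\sqrt{ua\sigma\log r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda_1^*\le\dots\le\lambda_r^*$ be the successive minima of $\bbZ^r$ for the norm $|g\eta|$.
Applying Proposition \ref{covolume} to vectors that realise the first $u$ minima, we get
\[
(\lambda_u^*)^u\ge\lambda_1^*\cdots\lambda_u^*\ge Q^{-\Delta\sqrt u}.
\]
Up to bounded factors, this norm is dual to the norm $\max_iQ^{-c_i}|\xi_i\cdot y|$ that defines the $\lambda_i$.
Mahler's duality theorem \cite[Chapter VIII]{Cas} therefore gives $\lambda_i\lambda_{r+1-i}^*\le K$.
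This proves the upper bound in \eqref{minima}, after enlarging $C$.

For the lower bound, consider the adjoint system $Y'=-A^{\top}Y$.
Its fundamental matrix is $(\Phi^{-1})^\top$, so it also has size at most $\sigma$.
Its invariant subspaces are the annihilators of those of \eqref{system}.
Moreover,
\[
\dim\big(B^\perp+(M_\gamma B)^\perp\big)-\dim B^\perp=\dim(B+M_\gamma B)-\dim B.
\]
Hence $B^\perp$ is $a$-admissible for the adjoint system whenever $B$ is $a$-admissible for \eqref{system}.

We may thus apply Proposition \ref{covolume} to the adjoint system, to the dual basis of $(\xi_i)$ in reverse order, and to the weights $-c_r\le\dots\le-c_1$.
Up to the order of the coordinates, the map $g$ becomes $y\mapsto(Q^{-c_i}\xi_i\cdot y)_i$.
The argument above then gives $\lambda_u\ge Q^{-\Delta/\sqrt u}/K$, and we enlarge $C$ once more.
\end{proof}

\section{Applications}\label{sec7}

In both applications $\Sigma=\{0,1\}$.
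We write $\theta=z\,\dd/\dd z$.

\subsection{Hypergeometric equations}

\begin{proof}[Proof of Theorem \ref{hyp}]
The functions
\[
F_i(z)=z^{\beta_i}\sum_{n=0}^\infty u_{i,n}z^n,\qquad u_{i,n}=\prod_{k=1}^r\frac{(\beta_i-\alpha_k)_n}{(\beta_i-\beta_k+1)_n},
\]
form a basis of solutions of $\prod_k(\theta-\beta_k)F=z\prod_k(\theta-\alpha_k)F$.
With $\vartheta=N\theta$, the vector $Y=(F,\vartheta F,\dots,\vartheta^{r-1}F)^\top$ satisfies a system of the form in Lemma \ref{size}.
The value at $x$ of the solution attached to $F_i$ is proportional to $\operatorname{diag}(N^j)\,\xi_i$.
This fixed rational change of coordinates alters the minima only by bounded factors.

Take for $\mathcal G$ the circle $|z|=|x|$ and a simple loop around $1$.
By \cite[\S\S2--3]{BH}, the monodromy is irreducible because no $\alpha_k-\beta_i$ is an integer, and the matrix $M_\gamma-I$ of the second loop has rank at most $1$.
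Each $F_i$ is an eigenvector for the first loop.
So the span of any subset of the $F_i$ is $1$-admissible.

It remains to check the second hypothesis of Lemma \ref{size}.
Let $p\nmid N$.
Each Pochhammer symbol in $u_{i,n}$ is a product of $n$ consecutive non-zero terms of a progression with difference $1$ in $N^{-1}\bbZ$.
The number of these terms divisible by $p^e$ is $\lfloor n/p^e\rfloor$ or $\lfloor n/p^e\rfloor+1$, and it is zero when $p^e>Kn$.
Consequently
\[
\ord_pu_{i,n}\ge-r\log_p(Kn)\qquad(n\ge1).
\]

Write the fundamental matrix given by the $F_i$ as $\mathcal H(z)\operatorname{diag}(z^{\beta_i})$, where $\mathcal H$ is a matrix of power series.
Liouville's formula gives
\[
\det\mathcal H=\mathcal V\,(1-z)^{\sum_k(\alpha_k-\beta_k)},
\]
where $\mathcal V$ is the Vandermonde determinant of the distinct integers $N\beta_i$.
The second factor is a unit in $\bbZ_p[[z]]$.

Since $z^jY^{(j)}/j!=\binom\theta jY$, we have $z^jA_j\mathcal H=\mathcal H_j$, where $\mathcal H_j$ is obtained from $\mathcal H$ by multiplying the coefficient of $z^n$ in column $i$ by $\binom{n+\beta_i}j\in\bbZ_p$.
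Thus
\[
A_j^*=(1-z)^j\,\mathcal H_j\operatorname{adj}(\mathcal H)/\det\mathcal H.
\]
The left-hand side is a polynomial of degree at most $j$, so only the $u_{i,n}$ with $n\le j$ matter.
Its coefficients therefore have valuation at least $-r^2\log_p(Kj)-\ord_p\mathcal V$, which is at least $-2r^2\log_p(Kj)$ once $K\ge|\mathcal V|$.

As $r\le N$, Lemma \ref{size} gives $\sigma=C\log N$.
We conclude by applying Theorem \ref{main} to each of the $r!$ orderings of the basis.
\end{proof}

\subsection{Odd zeta values}

Let $m$ and $m'$ be positive even integers, and put $r=m+m'$.
Consider the system
\begin{equation}\label{chain}
\theta Y_1=0,\qquad\theta Y_{m+1}=\frac{1+z}{1-z}\,Y_m,\qquad\theta Y_i=Y_{i-1}\quad(i\ne1,m+1)
\end{equation}
at the point $x=-1$.

It has the form in Lemma \ref{size}, with $N=1$.
Its matrix is strictly triangular, so the transport matrix from $z$ to a nearby point $z'$ is a sum of iterated integrals of length less than $r$.
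The integrands have Taylor coefficients in $\bbZ[z^{-1},(1-z)^{-1}]$, and $A_j(z)$ is the coefficient of $(z'-z)^j$.
Each integration divides by an integer at most $j$.
Hence $\operatorname{lcm}(1,\dots,j)^rA_j^*$ has integer coefficients, and the size is at most $C\log r$.

Put $z=-e^w$, so that $\theta=\dd/\dd w$ and $x$ corresponds to $w=0$.
For any solution, $Y_m=X(w)$ is a polynomial of degree less than $m$, and $Y_{m-i}=X^{(i)}$.
For each such polynomial $X$, let $Y[X]$ be the solution whose last $m'$ components are
\begin{equation}\label{primitive}
Y_{m+1+j}(w)=-\int_{-\infty}^w\frac{(w-v)^j}{j!}\,\frac{X(v)}{1+e^{-v}}\,\dd v-\int_w^{\infty}\frac{(w-v)^j}{j!}\,\frac{X(v)}{1+e^{v}}\,\dd v
\end{equation}
for $0\le j<m'$.
Let $B$ be the space of all the $Y[X]$.
It is complementary to the space $W_0$ of solutions with $X=0$.
For $w_0\in\bbC$, let $Z[w_0]\in W_0$ be the solution with $Y_{m+1+j}=(w-w_0)^j/j!$.

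\begin{lemma}\label{admissible}
For a generating set $\mathcal G$ that does not depend on $m$ and $m'$, the space $B$ is $1$-admissible.
\end{lemma}

\begin{proof}
The singular points in the $w$-plane are the odd multiples of $\pi\ii$.
Take for $\mathcal G$ the images of two paths from $0$ to $2\pi\ii$, one passing to the left of $\pi\ii$ and one to the right.

Continue $Y[X]$ along either path.
One of the two integrals in \eqref{primitive} becomes the same integral for $X(w+2\pi\ii)$.
The other does so up to a residue at $v=\pi\ii$.
Thus
\[
M_\gamma Y[X]-Y[X(w+2\pi\ii)]\in\bbC\,Z[-\pi\ii],
\]
which proves (A) with $a=1$.

Let $W$ be an invariant subspace.
If $W\subset W_0$, then $W\cap B=0$.
Otherwise $W$ contains a solution with $X\ne0$.
Choose an odd multiple $w_0$ of $\pi\ii$ with $X(w_0)\ne0$.
A simple loop around $w_0$ changes this solution by a non-zero multiple of $Z[w_0]$.
So $W$ contains $Z[w_0+2\pi\ii k]$ for all $k\in\bbZ$, and these solutions span $W_0$.
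Hence $W+B=\bbC^r$, which proves (T).
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
For $0\le i<m$, let $\xi_{i+1}$ be the value of $Y[w^i]$ at $w=0$.
For $i>m$, let $\xi_i=e_i$.
By \eqref{primitive},
\begin{equation}\label{forms}
\xi_{i+1}\cdot y=i!\,y_{m-i}-\sum_{j=0}^{m'-1}\frac{(-1)^i+(-1)^j}{j!}\,I_{i+j}\,y_{m+1+j}\qquad(0\le i<m),
\end{equation}
where $I_k=\int_0^\infty v^k(1+e^v)^{-1}\,\dd v$.
For $k\ge1$ we have $I_{2k}=h_k$.

Let $s$ be large, and put
\[
L=\lceil(s\log s)^{2/3}\rceil,\qquad m=2(s-L),\qquad m'=2(s+L),
\]
so that $r=4s$.
Take $c_i=-m'/r$ for $i\le m$ and $c_i=m/r$ for $i>m$.
By Lemma \ref{admissible}, Theorem \ref{main} applies with $\Delta\le C\log s$, where $C$ is absolute.

Let $0<\delta\le1$.
Suppose that, for arbitrarily large $H=\max_j|q_j|$, there are integers $p_1,\dots,p_s$ with
\[
\bigg|\sum_{j=1}^sh_{i+j-1}q_j-p_i\bigg|\le H^{-1-\delta}\qquad(1\le i\le s).
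\]
For $0\le l<L$, define $y^{(l)}\in\bbZ^r$ by
\begin{align*}
y^{(l)}_{m+2(j+l)}&=m!\,(2j+2l-1)!\,q_j&&(1\le j\le s),\\
y^{(l)}_{m-2i+1}&=-\frac{2\,m!}{(2i-1)!}\,p_{i+l}&&(1\le i\le s-L),
\end{align*}
all other coordinates being zero.
These $L$ vectors are linearly independent, because their last $m'$ coordinates are, up to fixed scalings, distinct shifts of one non-zero vector.
By \eqref{forms}, for $1\le i\le s-L$ we have $\xi_{2i-1}\cdot y^{(l)}=0$ and
\[
\xi_{2i}\cdot y^{(l)}=2\,m!\,\bigg(\sum_{j=1}^sh_{i+l+j-1}q_j-p_{i+l}\bigg).
\]
The remaining forms are $O_s(H)$ at $y^{(l)}$.
With $Q=H^{2+\delta}$, it follows that
\[
\lambda_L\ll_sHQ^{-m/r}=Q^{1/(2+\delta)-1/2+L/(2s)}\le Q^{L/(2s)-\delta/6}.
\]
Comparing this with \eqref{minima} as $H\to\infty$, we obtain
\[
\frac\delta6\le\frac L{2s}+\frac{C\log s}{\sqrt L}\ll s^{-1/3}(\log s)^{2/3}.
\]
This is impossible if $\delta$ is a sufficiently large absolute multiple of $s^{-1/3}(\log s)^{2/3}$.
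Such a $\delta$ is at most $1$ when $s\ge s_0$, and the theorem follows.
\end{proof}

\end{document}
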